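\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathscr F}

\title[Virtual Euler classes]{Virtual Euler classes of taut foliations on hyperbolic $3$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every rational class in the dual Thurston norm unit ball of an oriented closed hyperbolic $3$--manifold pulls back, in some finite cover, to the real Euler class of a smooth transversely oriented taut foliation. This removes the Alexander polynomial hypothesis from Liu's criterion and proves Yazdi's virtual Euler class one conjecture. It also proves the hyperbolic case of Xie's extension of that conjecture to the interior of the ball.
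\end{abstract}

\maketitle

\section{Introduction}

The real Euler class of a taut foliation has dual Thurston norm at most one \cite{Th}. Thurston expected every even lattice point of norm one to arise in this way. Gabai and Yazdi showed that this is false \cite{Ya,GY}, and Yazdi asked whether it becomes true in finite covers \cite[Question 9.4]{Ya}.

\begin{conjecture}[Yazdi]\label{conj}
Let $M$ be an oriented closed hyperbolic $3$--manifold. Every even lattice point of $H^2(M;\R)$ of dual Thurston norm $1$ pulls back, in some finite cover, to the real Euler class of a transversely oriented taut foliation.
\end{conjecture}

We prove this conjecture by determining all the classes that are virtually realizable.

\begin{theorem}\label{main}
Let $M$ be an oriented closed hyperbolic $3$--manifold, and let $w\in H^2(M;\R)$ be a rational class of dual Thurston norm at most $1$. Then there is a finite cover $\tilde M$ of $M$ with a transversely oriented $C^\infty$ taut foliation whose real Euler class is the pullback of $w$.
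\end{theorem}

Both conditions on $w$ are necessary, since pullback to a finite cover preserves the dual norm.

\begin{corollary}\label{integral}
Let $M$ be as above. Every class in $H^2(M;\Z)$ of dual Thurston norm at most $1$ pulls back, in some finite cover, to the integral Euler class of a transversely oriented taut foliation. In particular, some finite cover of $M$ has a taut foliation with trivial tangent bundle.
\end{corollary}

These statements are proved in Section \ref{Sec-proof}.

The closest earlier result is Liu's criterion \cite[Theorem 1.2]{Liu}. It realizes a rational class $w$ of norm exactly $1$ in a cyclic cover, provided that a suitable class $\psi$, dual to the face containing $w$, has nonvanishing Alexander polynomial $\Delta^\psi_M(t)$. Liu used it to verify Conjecture \ref{conj} for examples with first Betti number $2$ or $3$, and proposed extending the conjecture to all rational points of norm $1$. Xie then extended it to the whole unit ball, for closed irreducible manifolds, and proved that version for aspherical graph manifolds \cite[Conjecture 1.2 and Theorem 1.3]{Xie}. Vertices of the ball are realized without passing to a cover, by work of Gabai \cite[Theorem 1.4]{GY}. In general a cover is needed, and every closed hyperbolic $3$--manifold has a finite cover that violates Thurston's original conjecture \cite{Liu0}. See \cite{Ya2} for a survey.

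Theorem \ref{main} needs no hypothesis on Alexander polynomials. It also includes the interior of the ball, where the foliations cannot have compact leaves. Unlike Liu's covers, ours are not cyclic over $M$ in general, and we give no bound on their degree.

Nonvanishing Alexander polynomials still enter the proof, but the class $\psi$ is no longer tied to the face containing $w$. It only has to vanish on certain curves, and this can always be arranged.

\begin{theorem}\label{null}
Let $L$ be a finite set of loops in an oriented closed hyperbolic $3$--manifold $M$. There are a finite cover $M'$ of $M$ and a primitive class $\psi\in H^1(M';\Z)$ such that $\Delta^\psi_{M'}(t)\neq0$ and $\psi$ vanishes on every elevation of every loop of $L$.
\end{theorem}

\subsection*{Ingredients}
Suppose that two taut foliations agree outside some solid tori. If $\psi$ vanishes on their cores, the solid tori lift to the cyclic covers dual to $\psi$. There we may switch from one foliation to the other on any chosen proportion of the lifts. If $\Delta^\psi\neq0$, the first Betti numbers of these covers stabilize, and the resulting Euler class is a convex combination of the two given ones. This use of cyclic covers and Betti numbers comes from Liu's medley construction \cite{Liu}. Changing an Euler class by refoliating solid tori is also a known device; see \cite{Ya,Xie}.

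The main task is to connect different fibrations by such modifications. We move along a segment in $H^1(M;\R)$ and perturb it in a tower of covers, until only solid tori remain in the guts at each wall that it crosses. This is a one-parameter version of Agol's virtual fibering argument \cite{Ag1,FK}. Agol's induction does not apply directly, because the guts at a wall are unwrapped by the covers. We use instead an integer, the \emph{width}, which this unwrapping preserves.

For Theorem \ref{null}, we kill the $k$th powers of the loops. We show that the corresponding cover of $M$ has first $\ell^2$--Betti number $O(k^{-2})$. That number is a multiple of $1/k$, so it vanishes.

\subsection*{Organization}
Section \ref{Sec-prelim} collects known results. Section \ref{Sec-null} proves Theorem \ref{null}. Section \ref{Sec-moves} introduces moves between foliations and realizes convex combinations. Section \ref{Sec-flat} contains a lemma on sutured manifolds, which is used in Section \ref{Sec-elem} to perturb segments. Section \ref{Sec-wall} turns the perturbed segments into chains of moves. Section \ref{Sec-proof} proves Theorem \ref{main} and Corollary \ref{integral}.

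\section{Sutured manifolds and their polytopes}\label{Sec-prelim}

In this preliminary section, we fix notation and state the results that we use on the Thurston norm and sutured manifolds. Manifolds are oriented, and $M$ is always connected, closed and hyperbolic. Foliations are smooth and transversely oriented. A first cohomology class and its pullbacks are denoted by the same letter. An \emph{elevation} of a map $X\to M$ to a finite cover $M'$ is a component of the fiber product $X\times_MM'$.

For a polytope $P$ and a linear function $\xi$, we write $P^\xi$ for the face on which $\xi$ is minimal, and say that $\xi$ \emph{exposes} this face. Let $x$ be the Thurston norm on $H^1(M;\R)$, and let $\B(M)\subset H^2(M;\R)\cong H_1(M;\R)$ be the dual unit ball. For a cover $p\colon M'\to M$ of degree $d$, we have $p_*\B(M')=d\,\B(M)$ \cite[Corollary 6.13]{Ga1}.

The classes of nonsingular closed $1$--forms are called \emph{fibered}. They form a union of open cones over top-dimensional faces of the norm ball. A rational fibered class $\xi$ determines a foliation by fibers, unique up to isotopy, whose Euler class is the vertex $\B(M)^\xi$ \cite{Th,LB}.

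The group $\pi_1M$ is \emph{RFRS} if there is a tower $M=M_0\leftarrow M_1\leftarrow\cdots$ of regular finite covers of $M$ such that $\bigcap\pi_1M_n=1$ and $\pi_1M_{n+1}$ contains the kernel of $\pi_1M_n\to H_1(M_n;\Q)$. Every $M$ has a finite cover with RFRS fundamental group. Every nonzero rational class in $H^1(M;\R)$ lies in the closure of a fibered cone of some regular finite cover \cite{Ag1,Ag3,Wi}.

We follow \cite{Ga1} for sutured manifolds $(N,R_+,R_-,\gamma)$. All sutures are annular. A \emph{decomposition} will mean a sutured decomposition of a taut sutured manifold along an incompressible surface, with taut result. Its \emph{class} is the element of $H^1(N;\Z)$ dual to the surface. A taut sutured manifold is \emph{reduced} if all its product disks and incompressible product annuli are boundary parallel.

\begin{theorem}\label{sutured}
Let $N$ be a connected taut sutured manifold.
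\begin{enumerate}
\item Finite covers of $N$ are taut. Every nonzero element of $H^1(N;\Z)$ is the class of a decomposition.
\item $N$ decomposes along product annuli and disks into products and reduced sutured manifolds. If $N$ is reduced, is neither a product nor a solid torus, and $\pi_1N$ contains no $\Z^2$, then the finite covers of $N$ are reduced.
\item There is a complexity $c(N)$, with values in a well-ordered set, such that $c(N_1)\le c(N)$ for each component $N_1$ of a decomposition of $N$. The inequality is strict if $N$ is reduced and not a product, and some component of the surface is not boundary parallel.
\end{enumerate}
\end{theorem}

Parts (1) and (3) are due to Gabai; see \cite{Ga1}, \cite[Lemma 0.7]{Ga2} and \cite[Section 3]{FK}. Part (2) follows from the characteristic submanifold theory of the pair $(N,R_+\cup R_-)$ \cite{JS}.

Let $N$ be a connected taut sutured manifold with $R_\pm\neq\emptyset$, or a closed aspherical $3$--manifold that is not a graph manifold. The pair $(N,R_+)$ is $\ell^2$--acyclic \cite{He,Lu}, so it has a torsion over the Linnell skew field of $\pi_1N$. The Newton polytope of this torsion is an integral polytope
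$$P(N)\subset H_1(N;\R),$$
defined up to translation \cite{FL,Du}. When $R_\pm\ne\emptyset$, the torsion is the determinant of one square matrix over $\Z[\pi_1N]$. Thus $P(N)$ is an actual polytope, rather than a formal difference, by \cite{Ki1}. Sums of polytopes are Minkowski sums, and equalities hold up to translation.

\begin{theorem}\label{polytope}
The polytopes $P(N)$ have the following properties.
\begin{enumerate}
\item If $N$ is closed, $2P(N)$ is the dual Thurston norm unit ball.
\item If a decomposition of class $\eta$ has components $N_i$, the images of the $P(N_i)$ have sum $P(N)^\eta$. For a decomposition along product annuli and disks, the sum is $P(N)$.
\item If $p\colon N'\to N$ is a connected cover of degree $d$, then $p_*P(N')=d\,P(N)$.
\item Interchanging $R_+$ and $R_-$ replaces $P(N)$ by $-P(N)$.
\item $P(N)$ is a point for a product, and a nondegenerate segment for a solid torus that is not a product.
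\end{enumerate}
\end{theorem}

Part (1) is due to Friedl and L\"uck \cite{FL}. Part (2) is Duan's decomposition formula \cite{Du}. Indeed, for suitable lifts of cells, the boundary matrices of $(N,R_+)$ have $\eta$--degree at least zero, and their degree zero part is the acyclic complex of the decomposed manifold. The relative cells of a product annulus or disk cancel. In (3), the torsion of $N'$ is the determinant of multiplication by the torsion $u$ of $N$, on a $d$--dimensional vector space over the smaller skew field. For any $\eta\in H^1(N;\Z)$, its lowest $\eta$--degree is $d$ times that of $u$. Part (4) is duality. In (5), if $R_+$ consists of $k$ annuli winding $q$ times around a solid torus, the torsion is $(t^q-1)^k/(t-1)$.

\section{Classes vanishing on prescribed curves}\label{Sec-null}

In this section, we prove Theorem \ref{null}. Write $M=\HH^3/\pi$. After enlarging $L$, discarding trivial loops and taking roots, we may assume that $L$ consists of generators $\gamma_1,\dots,\gamma_s$ of pairwise nonconjugate maximal cyclic subgroups, with $s\geq 1$. Let $\ell_i$ be their translation lengths and let $\ell=\min\ell_i$. An \emph{$L$--axis} is the axis of a conjugate of some $\gamma_i$. Let $K_k$ be the normal closure of $\gamma_1^k,\dots,\gamma_s^k$, and put $G_k=\pi/K_k$. The following hold for all sufficiently large and divisible $k$.
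\begin{itemize}
\item[(F1)] $G_k$ is infinite hyperbolic, and the order of each finite subgroup divides $k$.
\item[(F2)] For $o\in\HH^3$ and $1\ne g\in K_k$, there is an axis of a conjugate of some $\gamma_i$ on which the nearest point projections of $o$ and $go$ are at least $3k\ell_i/4$ apart.
\item[(F3)] $G_k$ is virtually compact special, and hence virtually RFRS.
\end{itemize}
The first two statements belong to small cancellation theory over hyperbolic groups, (F2) being Greendlinger's lemma \cite{Ol,De,Co1,Co2}. The third is Wise's malnormal special quotient theorem \cite{Wi,AGM}, combined with \cite{Ag1,Ag3}.

Fix $o\in\HH^3$ and write $|g|=d(o,go)$. Below, $C$ denotes constants independent of $k$ and $o$.

\begin{lemma}\label{count}
For large $k$, the sum $\Sigma$ of $e^{-|g|}$ over all $1\neq g\in K_k$ with $|g|\le 2k^2$ is at most $Ck^4e^{-k\ell/2}$.
\end{lemma}

\begin{proof}
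Given $g$, take an axis $A$ as in (F2). Let $p,q\in A$ be the projections of $o,go$, and put $a=d(o,p)$, $b=d(p,q)$, $a'=d(q,go)$. Then $|g|\ge a+b+a'-C$. Let $h$ be the conjugate of $\gamma_i^{\pm k}$ with axis $A$ that moves $q$ in the direction of $p$, and put $g'=hg\in K_k$. Since $d(p,hq)=|b-k\ell_i|\le b-k\ell/2$, hyperbolicity gives
$$|g'|+2d(p,[o,g'o])-C\le d(o,p)+d(p,g'o)\le a+b+a'-k\ell/2 .$$
Hence
$$|g|\ge |g'|+2d(A,[o,g'o])+k\ell/2-C.$$
For large $k$, both $|g'|$ and $d(A,[o,g'o])$ are therefore at most $2k^2$.

The pair $(g',A)$ leaves at most two possibilities for $g$. At most $Ck^2e^{2r}$ of the $L$--axes come within distance $r$ of $[o,g'o]$. Summing over $A$ and then over $g'$, which may be trivial, we get $\Sigma\le Ck^4e^{-k\ell/2}(1+\Sigma)$. As $\Sigma$ is finite, the lemma follows.
\end{proof}

The next proof starts from the mean value formula for harmonic forms used by Brock and Dunfield \cite{BD}. For related results on $\ell^2$--Betti numbers of Dehn fillings, see \cite{PS}.

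\begin{lemma}\label{l2}
For sufficiently large and divisible $k$, the $G_k$--cover $Y=\HH^3/K_k$ of $M$ has $b_1^{(2)}(Y;G_k)=0$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector at $o$. Let $r$ be the distance from $o$ and $\vartheta$ the angle with $v$. The function
$$u_v=\tfrac32\left(\coth r-\frac{r}{\sinh^2r}\right)\cos\vartheta$$
is harmonic, its gradient at $o$ is $v$, and $|du_v|\le Ce^{-r}$. Put $R=k^2$. Let $\beta$ equal $du_v$ on the ball $B$ of radius $R$ about $o$, and zero elsewhere. The angular part of $du_v$ shows that $\nu=\|\beta\|^2\ge R/C$. For any harmonic function $u$ on $\HH^3$, Green's formula and the orthogonality of spherical harmonics give
$$\int\langle du,\beta\rangle=\nu\,du(v).$$

An $L^2$ harmonic $1$--form $\omega$ on $Y$ lifts to such a $du$. Thus $\nu\,\omega(v)=\langle\omega,\bar\beta\rangle$, where $\bar\beta$ is the form on $Y$ obtained by summing $\beta$ over $K_k$. We have $\|\bar\beta\|^2=\sum_{g\in K_k}\langle\beta,g^*\beta\rangle$, and only terms with $|g|\le2R$ contribute. For $\delta=|g|>0$, the mean of $e^{-d(go,\cdot)}$ on the sphere of radius $r$ about $o$ is
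$$\frac1{2\sinh r\sinh \delta}\int_{|r-\delta|}^{r+\delta}e^{-t}\sinh t\,dt\le\frac{r}{2\sinh r\sinh \delta}.$$
Integrating over $B$ gives $|\langle\beta,g^*\beta\rangle|\le CR^2e^{-|g|}$. By Lemma \ref{count}, $\|\bar\beta\|^2\le2\nu$ for large $k$.

So the functional $\omega\mapsto\omega(v)$ on $L^2$ harmonic $1$--forms has squared norm at most $2/\nu$, for every $o$ and $v$. By the $L^2$ Hodge--de Rham theorem \cite{Lu}, the number $b_1^{(2)}(Y;G_k)$ is the integral over $M$ of the sum of these squared norms over an orthonormal frame. Therefore
$$b_1^{(2)}(Y;G_k)\le 6\operatorname{vol}(M)/\nu\le C/k^2 .$$
Virtually compact special groups satisfy the strong Atiyah conjecture \cite{Sc}. By (F1) and (F3), this means that $b_1^{(2)}(Y;G_k)\in\frac1k\Z$. It is therefore zero for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{null}]
We use the following theorem of Kielak \cite[Theorem 5.2]{Ki2}. Let $G$ be a nontrivial finitely generated RFRS group, and let $C_*$ be a finite free $\Q G$--complex whose $\ell^2$--Betti numbers vanish in degrees at most $1$. Then there are a finite index subgroup $H$ and an epimorphism $\psi\colon H\to\Z$ such that $C_*$ is exact in degrees at most $1$ over the Novikov ring $\widehat{\Q H}{}^\psi$.

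By Lemma \ref{l2}, this applies to $C_*(Y;\Q)$ and a finite index RFRS subgroup of $G_k$. Put $M'=Y/H$. Exactness provides a chain contraction in degrees at most $1$, so it survives the ring homomorphism $\widehat{\Q H}{}^\psi\to\Q((t))$. Hence $H_1(M';\Q((t)))=0$, that is, $\Delta^\psi_{M'}(t)\neq0$. Every elevation of a loop of $L$ has finite order in $H$, so $\psi$ vanishes on it.
\end{proof}

We record one more consequence of (F2) and (F3).

\begin{lemma}\label{separate}
If $H\le\pi$ is not cyclic, there are a finite cover $M'$ and a class in $H^1(M';\Z)$ that vanishes on all elevations of loops of $L$, but not on $H\cap\pi_1M'$.
\end{lemma}

\begin{proof}
Let $a,b\in H$ generate a Schottky group. The axes of the elements $a^nb$, $n\geq1$, are distinct and meet a fixed compact set. So some $h=a^nb$ has an axis that is not an $L$--axis. Its projections to the $L$--axes have uniformly bounded length. By (F2), $h$ has infinite order in $G_k$ for large $k$. By (F3), some homomorphism from a finite index subgroup of $G_k$ to $\Z$ is nonzero on a power of $h$. This homomorphism gives the required class.
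\end{proof}

\section{Moves between foliations}\label{Sec-moves}

In this section, we introduce the modifications of foliations that we use, and show how to average Euler classes along them.

\begin{definition}\label{move}
Two taut foliations on $M$ differ by a \emph{move} if there is a finite disjoint union $V\subset M$ of closed balls and solid tori, called the \emph{support}, such that:
\begin{enumerate}
\item the foliations agree outside a compact subset of $\operatorname{int}V$;
\item every point outside $\operatorname{int}V$ lies on an immersed loop positively transverse to both foliations.
\end{enumerate}
A \emph{chain} is a finite sequence of taut foliations in which consecutive terms differ by a move.
\end{definition}

Chains lift to finite covers. A transverse loop through a point can be perturbed to pass through any nearby point. So the loops in (2) may be taken from finitely many $C^1$--compact families, each lying in one free homotopy class. They then have bounded length, and remain transverse to all $C^0$--close plane fields. The same applies to closed transversals through all the points of a single taut foliation.

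\begin{lemma}\label{isotopy}
Isotopic taut foliations are joined by a chain of foliations isotopic to them.
\end{lemma}

\begin{proof}
By compactness of the isotopy, it suffices to join $\F$ to $g^*\F$ when $g=\exp X$ for a sufficiently $C^1$--small vector field $X$. Fix a partition of unity $(\chi_i)$ subordinate to balls, and put $g_j=\exp((\chi_1+\dots+\chi_j)X)$. The foliations $g_j^*\F$ are all $C^0$--close to $\F$, and consecutive ones agree outside a ball.
\end{proof}

\begin{lemma}\label{pencil}
Let $f_0,f_1\colon M\to\R/\Z$ be smooth and let $\epsilon>0$. Suppose that the critical set of $f_0$ is a possibly empty link $\Lambda\subset f_0^{-1}(0)$, on which $df_1$ has no zero. Suppose that every point of $M\setminus\Lambda$ lies on a loop along which $df_0>\epsilon|df_1|$. Let $a,b\in[-\epsilon,\epsilon]$, both nonzero if $\Lambda\ne\emptyset$.

Then $df_0+a\,df_1$ and $df_0+b\,df_1$ are nonsingular. Their kernels are joined by a chain in which every term has the Euler class of one of the two ends.
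\end{lemma}

\begin{proof}
Let $f=(f_0,f_1)$, a map to the torus with coordinates $(u,v)$. Call a smooth function $\rho$ on the torus \emph{admissible} if $|\rho|\le\epsilon$ and, when $\Lambda\neq\emptyset$, it has no zero on $\{u=0\}$. For such $\rho$, the form $f^*(du+\rho\,dv)$ is nonsingular. It is integrable, being pulled back from a surface, so it defines a foliation $\F_\rho$. The given loops are transverse to every $\F_\rho$, so these foliations are taut. By linear interpolation, $e(\F_\rho)$ depends only on the sign of $\rho$ on $\{u=0\}$, and is independent of $\rho$ if $\Lambda=\emptyset$. We make two observations.

First, let $\rho_s(y)=\rho(y+sY)$ be a path of admissible translates, and put $\lambda_s=du+\rho_s\,dv$. Choose vector fields $X_s$ on $M$ with
\begin{equation}\label{moser}
(f^*\lambda_s)(X_s)=-\lambda_s(Y)\circ f.
\end{equation}
If $h$ is a local first integral of $\lambda_0$, then $h(f+sY)$ is constant along the flow of $X_s$. So the foliations $\F_{\rho_s}$ are isotopic, and Lemma \ref{isotopy} applies.

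Second, if admissible functions $\rho,\rho'$ agree near $\{u=0\}$, then $\F_\rho$ and $\F_{\rho'}$ are joined by a chain. To see this, apply Sard's theorem to $f_1$ on the level surfaces of $f_0$. Every circle $\{u=u_0\}$ with $u_0\ne0$ contains a regular value of $f$. By a partition of unity, we may thus assume that $\rho'-\rho$ is supported inside a disk that has a translate in the $v$--direction consisting of regular values. Such translations preserve admissibility. By the first observation, we may assume that the disk itself consists of regular values. Its preimage is a union of solid tori disjoint from $\Lambda$, and is the support of a move. Condition (2) holds at a point of $\Lambda$ too, by dragging a transverse loop along a plaque.

Now choose $\rho=\rho(u)$ equal to $a$ near $0$, equal to $b$ near $1/2$, and bounded by $\epsilon$. If $\Lambda\ne\emptyset$, let it have one zero $s_0$ in $[0,1/2]$ when $ab<0$, and none otherwise. Put $\rho_s(u)=\rho(u+s)$. The second observation joins $\F_a$ to $\F_{\rho_0}$, and $\F_{\rho_{1/2}}$ to $\F_b$. The first handles the parameters $s\in[0,1/2]$ away from $s_0$.

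It remains to cross $s_0$. Let $V$ be a tubular neighborhood of $\Lambda$. Equation \eqref{moser} can be solved smoothly on $M\setminus\Lambda$ for all $s$. Cut off the solution near $\Lambda$, and integrate it from $s_0-\delta$ to $s_0+\delta$. For small $\delta$, this gives a diffeomorphism $C^1$--close to the identity. It carries $\F_{\rho_{s_0-\delta}}$ to a foliation that agrees with $\F_{\rho_{s_0+\delta}}$ outside a compact subset of $\operatorname{int}V$. A compact family of the given loops, covering $M\setminus\operatorname{int}V$, is transverse to both. So this last step is a move.
\end{proof}

The following construction plays the role of Liu's medley construction.

\begin{proposition}\label{average}
Let $\F_0=\F^i_0,\F^i_1,\dots,\F^i_{k_i}$ be finitely many chains on $M$ with a common first term. Let
$$w=\mu_0\,e(\F_0)+\sum_i\sum_{j=1}^{k_i}\mu^i_j\,e(\F^i_j),$$
where the coefficients are positive rationals with sum $1$. Then the pullback of $w$ to some finite cover is the real Euler class of a taut foliation.
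\end{proposition}

\begin{proof}
Let $V^i_j$ be the support of the move from $\F^i_{j-1}$ to $\F^i_j$. Let $L$ consist of the cores of all the solid tori, together with the finitely many free homotopy classes of transverse loops for all the moves. Replace $M$ by the cover given by Theorem \ref{null}, and lift everything. Now $\psi$ vanishes on each component of each $V^i_j$, and on all the transverse loops.

Since $\Delta_M^\psi(t)\neq0$, the finite cyclic covers dual to $\psi$ have first Betti number at most $\deg\Delta_M^\psi+1$ \cite[Section 3]{Liu}. Replace $M$ by one of these covers with maximal first Betti number, and $\psi$ by the corresponding primitive class. Then each $m$--fold cyclic cover $\kappa\colon\tilde M\to M$ dual to $\psi$ induces an isomorphism on real first homology.

Fix a map $M\to\R/\Z$ representing $\psi$, and lift it to $h\colon\tilde M\to\R/m\Z$. Each component of $V^i_j$ has $m$ lifts. Label them by $\Z/m$ so that, on the lift labelled $a$, the value of $h$ is at bounded distance from $a$. The transverse loops lift to loops on which $h$ varies by a bounded amount. All these bounds are independent of $m$.

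For large and divisible $m$, choose intervals $I^i_1\supset\dots\supset I^i_{k_i}$ in $\Z/m$ with
$$|I^i_j|=m(\mu^i_j+\dots+\mu^i_{k_i}),$$
the intervals $I^i_1$ being disjoint. Since all the coefficients are positive, we can arrange that the distances between their endpoints tend to infinity with $m$. Start with the pullback of $\F_0$. For $j=1,2,\dots$ in turn, replace $\F^i_{j-1}$ by $\F^i_j$ on the lifts of $V^i_j$ labelled by $I^i_j$. This makes sense because, at that stage, the foliation equals $\F^i_{j-1}$ near those lifts. Call the result $\tilde\F$.

To prove tautness, it suffices to find a closed transversal through each compact leaf, since noncompact leaves always have one \cite{CC}. Take a point of such a leaf, and a large fixed interval $J$ around its $h$--value. For large $m$, there are $i,j$ such that, over $J$, the foliation $\tilde\F$ is obtained from $\F^i_{j-1}$ by switching to $\F^i_j$ on some lifts of $V^i_j$. The leaf is not contained in one of these lifts, as compact leaves of taut foliations are nonseparating. So it contains a nearby point outside their interiors. The lifted loop through that point is positively transverse to both $\F^i_{j-1}$ and $\F^i_j$, and hence to $\tilde\F$.

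Finally, view Euler classes in first homology. A move changes the Euler class by a sum of relative Euler classes, one for each component of its support. Switching on one lift of a component contributes the lift of the corresponding class. Therefore
$$\kappa_*e(\tilde\F)=m\,e(\F_0)+\sum_{i,j}|I^i_j|\bigl(e(\F^i_j)-e(\F^i_{j-1})\bigr)=mw.$$
The pullback of $w$ has the same image, and $\kappa_*$ is injective.
\end{proof}

\section{Classes constant on the polytope}\label{Sec-flat}

This section prepares for Section \ref{Sec-elem}. The following lemma is close to results of Juh\'asz on the sutured Floer polytope \cite{Ju} and of Agol and Zhang on guts \cite{AZ}. We prove the form that we need.

\begin{lemma}\label{flat}
Let $N$ be a connected reduced taut sutured manifold with $R_\pm\neq\emptyset$. Suppose that $\pi_1N$ contains no $\Z^2$, and that $N$ is neither a product nor a solid torus. If a nonzero class $\eta\in H^1(N;\Z)$ is constant on $P(N)$, then $N$ has a decomposition of class zero with at least two components that are not products. All its components have complexity less than $c(N)$.
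\end{lemma}

\begin{proof}
Let $Q$ be a connected surface of genus two with one boundary circle for each suture, or let $Q$ be empty if there are no sutures. Glue $Q\times I$ to $N$ along the sutures. The result $W$ is taut and atoroidal, and its surfaces $R_\pm$ are closed, with components of genus at least two. The class $\eta$ extends over $W$, since the sum of the sutures bounds in $N$. The extension is constant on $P(W)$ by Theorem \ref{polytope}(2).

Call a closed surface $H\subset\operatorname{int}W$ \emph{horizontal} if it has no spheres or tori, $\chi(H)=\chi(R_+)$, and it is the frontier of a submanifold containing $R_+$ and missing $R_-$. Such a surface is norm-minimizing and incompressible, and its two sides are taut.

Suppose that neither side of some horizontal $H$ is a product. Minimize its intersection with $\partial Q\times I$. Then $H\cap(Q\times I)$ consists of parallel copies of $Q$. There is only one copy, because $H\cap N$ is homologous to $R_+(N)$ and so has Euler characteristic at most $\chi(R_+(N))$. Thus $H\cap N$ gives the required decomposition. Its components are not all boundary parallel, so the complexity drops.

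We now assume that every horizontal surface has a product on one side, and deduce that $\eta|_N=0$.

\emph{Step 1: every essential annulus $A\subset W$ is isotopic into $Q\times I$.}
If $A$ joins $R_-$ to $R_+$, this holds because $N$ is reduced. Otherwise, say $\partial A\subset R_+$. Let $U$ be a regular neighborhood of $R_+\cup A$, together with the solid tori bounded by any tori in its frontier. The frontier of $U$ is horizontal. As $A$ is essential, $U$ is not a product, so the other side is a product and $W\cong U$. But product annuli cut $U$ into products and a solid torus. These annuli can be isotoped into $Q\times I$, so $N$ is a product or a solid torus. This is a contradiction.

\emph{Step 2: a folded surface.}
By Step 1, the double $DW$ is not a graph manifold. Let $\alpha\in H^1(DW;\Z)$ be dual to $R_+$, and let $\hat\eta$ be the pullback of $\eta$ by the folding map $DW\to W$. Decompose $DW$ along $R_+\cup R_-$. By Theorem \ref{polytope}(2) and (4), $\hat\eta$ is constant on $P(DW)^\alpha$. So $x(\alpha+s\hat\eta)$ is affine in $s$ near zero. After changing the sign of $\eta$ if necessary, a large integer $K$ satisfies
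$$x(K\alpha+\hat\eta)\le K|\chi(R_+)|.$$

Represent $K\alpha+\hat\eta$ by an incompressible norm-minimizing surface without spheres that meets $R_\pm$ in essential curves. Its two halves fold to incompressible surfaces $S,S'\subset W$ with common boundary, where $S$ is dual to $\eta$. Isotope $S'$ relative to its boundary so that the interiors meet transversely in essential circles. Perform oriented cut and paste along these circles, and push the common boundary curves into the interior. We obtain a closed embedded surface $H$ without spheres, with $|\chi(H)|\le K|\chi(R_+)|$. Since the folding map has degree zero, $[H]=K[R_+]$. Outside thin neighborhoods of the curves just mentioned, $H$ coincides with $S\cup S'$.

\emph{Step 3: the levels of $H$.}
There is a locally constant integer function $\phi$ on $W\setminus H$ that increases by one across $H$, and equals $0$ on $R_-$ and $K$ on $R_+$. For $1\le j\le K$, the frontier $H_j$ of $\{\phi\ge j\}$ is homologous to $R_+$. Thus $|\chi(H_j)|\ge|\chi(R_+)|$. Equality must hold for every $j$, and all other components of $H$ are tori.

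Each torus in $H$ contains an essential loop, so it bounds a solid torus. Inside such a solid torus, $H$ has only tori, by minimality of the $H_j$. Discard all the tori, extending $\phi$ constantly over the outermost solid tori. The $H_j$ become nested horizontal surfaces. By our assumption, for some $j$ the closure $W'$ of $\{\phi=j\}$ is obtained from $W$ by removing boundary collars.

The part of $S$ in the interior of $W'$ lies in the union $U'\subset W'$ of the discarded solid tori and the parts of the thin neighborhoods in $W'$. These are solid tori that meet one another and $\partial W'$ in $\pi_1$--injective annuli. Since $W'$ is atoroidal, we can enlarge $U'$ to a disjoint union of solid tori meeting $\partial W'$ in such annuli. Now $\eta$ is dual to a relative cycle in $U'$. The solid tori that miss $\partial W'$ carry no second homology. By Step 1, the others can be isotoped off a copy of $N$ in $W'$. Hence $\eta|_N=0$, a contradiction.
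\end{proof}

\section{Segments of elementary classes}\label{Sec-elem}

Let $L$ be a finite set of loops in $M$, and let $M'$ be a finite cover. A polytope in $H_1(M';\R)$ is \emph{spanned by $L$} if a translate of it lies in the linear span of the elevations of loops of $L$.

\begin{definition}
A nonzero class $\alpha\in H^1(M;\R)$ is \emph{elementary} if there is a finite set $L$ of loops in $M$ such that $\B(M')^\alpha$ is spanned by $L$ for every finite cover $M'$.
\end{definition}

The purpose of this section is to prove the following.

\begin{proposition}\label{segment}
Suppose that $\pi_1M$ is RFRS, and let $\beta,\theta\in H^1(M;\Z)$ be linearly independent. There are a finite cover $M'$ and classes $\beta'\in H^1(M';\Q)$ arbitrarily close to $\beta$ such that $\beta'+s\theta$ is elementary for all $s\in[0,1]$.
\end{proposition}

Fix $\theta$, an RFRS tower $(M_n)$, and an ordered basis of each $H^1(M_n;\Z)$.

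A \emph{piece of level $n$} is a taut sutured manifold $N$ with a map to $M_n$, such that each component has $R_\pm\ne\emptyset$ and is $\pi_1$--injective. For a finite cover $M'\to M_n$, let $P(N;M')\subset H_1(M';\R)$ be the sum of the images of the polytopes of all elevations of $N$. Theorem \ref{polytope} has two consequences.
\begin{itemize}
\item $P(N;M')$ projects onto a dilate of $P(N;M_n)$. So the face exposed by a class from $M_n$ is the preimage of the face that it exposes downstairs.
\item If $N_1$ comes from a decomposition of $N$ whose class is a positive multiple of the restriction of $\eta\in H^1(M_n;\Q)$, then $P(N_1;M')=P(N;M')^\eta$ for all $M'$.
\end{itemize}

For $m\ge n$, list the chosen bases at levels $n,\dots,m$ consecutively as $\xi_1,\dots,\xi_k$. An \emph{$[n,m]$--face} of a polytope $P$ is a face of the form
$$\bigl(\cdots(P^{\xi_1+r_1\theta})^{\xi_2+r_2\theta}\cdots\bigr)^{\xi_k+r_k\theta},\qquad r_i\in\Q.$$
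A piece $N$ of level $n$ is \emph{tame} if there are $m\ge n$ and a finite set $L$ of loops in $M$ such that, for every finite cover $M'\to M_m$, all $[n,m]$--faces of $P(N;M')$ are spanned by $L$. It is \emph{inert} if one can take $L=\emptyset$, so that these faces are points.

Both properties depend only on the polytopes, persist when $m$ is increased, and can be checked on components. They are unaffected by decomposition along product annuli and disks. Products are inert, and solid tori are tame. We will show that every piece is tame.

For a connected piece $N$, let $\operatorname{len}N$ be the length of the interval $\theta(P(N))$, and write $\theta(\pi_1N)=d\Z$ with $d\ge0$. The \emph{width} of $N$ is $(\operatorname{len}N)/d$, or zero if $d=0$. It is an integer because $P(N)$ is integral. Under a decomposition, the lengths of the components add up to the $\theta$--length of the corresponding face, and $d$ is replaced by multiples of itself. So width does not increase. If a component has the same positive width as $N$, the face has \emph{full length}, meaning that it meets both $P(N)^\theta$ and $P(N)^{-\theta}$.

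Call a connected piece of level $n$ \emph{thin} if every class of $H^1(M_n;\Q)$ restricts on it to a multiple of $\theta$. We will use two operations.

\smallskip\noindent
(A) \emph{Passing to a face.} The polytope $P(N;M_n)$ has finitely many $[n,n]$--faces $E$. For each one, decompose $N$ successively along the classes $\xi_i+r_i\theta$ that define it, doing nothing on a component where the class vanishes. This gives a piece $N_E$ with thin components, whose polytopes are the faces over $E$. Each of these polytopes is an $[n,n]$--face of itself. So if every $N_E$ is tame, or inert, then so is $N$.

\smallskip\noindent
(B) \emph{Passing to the next level.} Let $N$ be thin. By the RFRS condition, its elevations to $M_{n+1}$ are cyclic covers dual to $\theta|_N$, or homeomorphic copies if $\theta|_N=0$. Both $\operatorname{len}N$ and $d$ are multiplied by the degree, so the width is unchanged. The $[n,n]$--faces of $P=P(N;M')$ are $P$ and $P^{\pm\theta}$. Every $[n+1,m]$--face of $P^{\pm\theta}$ is an $[n+1,m]$--face of $P$, by taking the first $|r_i|$ large. So if all the elevations are tame, or inert, then so is $N$.

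\smallskip
The first case is Agol's argument \cite{Ag1}, in the form given in \cite{FK}.

\begin{lemma}\label{inert}
A connected piece of width zero is inert.
\end{lemma}

\begin{proof}
Decomposing along $\theta$ changes none of the polytopes, so we may assume $\theta|_N=0$. We induct on $c(N)$, and may assume that $N$ is reduced and not a product. Then $\pi_1N\ne1$. As long as all classes vanish on the elevations of $N$, these lift homeomorphically to the next level. Since $\bigcap\pi_1M_n=1$ and the covers are regular, we reach a level at which every elevation is a copy of $N$ on which some class is nonzero. There, all components produced by (A) have smaller complexity, so they are inert. By (A) and (B), $N$ is inert.
\end{proof}

\begin{lemma}\label{point}
If $N$ is a connected piece and every $P(N;M')$ is a point, then $N$ is a product.
\end{lemma}

\begin{proof}
Take a counterexample of least complexity, which we may assume to be reduced. As above, it lifts homeomorphically to a level where some class is nonzero on it. That class is constant on $P(N)$. By Theorem \ref{polytope}(5), $N$ is not a solid torus. Lemma \ref{flat} then gives a counterexample of smaller complexity.
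\end{proof}

\begin{lemma}\label{tame}
Every piece is tame.
\end{lemma}

\begin{proof}
Suppose not. Let $\omega$ be the least width of a connected piece, of any level, that is not tame. Then $\omega>0$ by Lemma \ref{inert}. Call a connected piece \emph{bad} if it has width $\omega$ and is not tame. Operation (A) takes a bad piece to a bad thin piece, necessarily through a face of full length. Operation (B) takes a bad thin piece to a bad piece of the next level.

Call a piece \emph{sharp} if both faces $P(N;M')^{\pm\theta}$ are points for every $M'$. Sharpness passes to components and elevations, and is preserved by decompositions whose face has full length.

\emph{Step 1: there is a sharp bad piece.}
Start with a bad piece $N$ of level $n$. The faces $P(N;M')^{\pm\theta}$ are the polytopes of pieces on which $\theta$ vanishes. By Lemma \ref{inert}, their $[n,m]$--faces are points for some $m$. Apply (A) and (B) alternately to obtain a bad piece $N'$ of level $m+1$.

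For a face of full length, taking that face commutes with taking the faces exposed by $\pm\theta$. Passing to a component or an elevation replaces a polytope by a Minkowski summand. So each of $P(N';M')^{\pm\theta}$ is a summand of an $[n,m]$--face of $P(N;M')^{\pm\theta}$. Hence $N'$ is sharp.

\emph{Step 2: a minimal root.}
A \emph{root} of $N$ is a connected piece $Z$ of level $0$ of which $N$ is an elevation. For instance, $N$ itself, mapped down to $M_0$, is a root. Choose a sharp bad piece $N$, of some level $n$, and a root $Z$, with $c(Z)$ as small as possible.

We may assume that $Z$ is reduced. Indeed, decompose $Z$ along product annuli and disks, lift the decomposition to $N$, and keep a component that is not tame. That component is again sharp and bad. As $N$ is not tame, neither $N$ nor $Z$ is a product or a solid torus. By Theorem \ref{sutured}(2), $N$ is reduced.

\emph{Step 3: $P=P(N;M_n)$ is a segment.}
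Choose an $[n,n]$--face $E$ for which $N_E$ is not tame. It has dimension at most one and has full length. So it is the segment joining the points $P^\theta$ and $P^{-\theta}$. Suppose $E\ne P$.

The deck group of $N\to Z$ is a subgroup of the deck group of $M_n\to M_0$. It fixes $\theta$ and preserves $P$ up to translation. It therefore preserves the convex cone of classes that expose $E$. By averaging, $E$ is exposed by an invariant rational class $\eta$. A positive multiple of $\eta|_N$ is the pullback of an integral class on $Z$, which is nonzero because $E\neq P$.

Decompose $Z$ along that class, and lift the decomposition to $N$. The result has the same polytopes as $N_E$, so one of its components is sharp and bad. That component has a root of complexity less than $c(Z)$, which is a contradiction.

\emph{Step 4: $N$ is thin.}
Otherwise, some rational class $\xi$ on $M_n$ does not restrict to a multiple of $\theta$. By Step 3, some $\xi+r\theta$ is constant on $P(N)$, and it is nonzero on $N$. Lemma \ref{flat} gives a decomposition of class zero with at least two components that are not products. These components are sharp, so they have positive length by Lemma \ref{point}. Every component therefore has length less than $\operatorname{len}N$, and width less than $\omega$. So all the components are tame. The decomposition does not change the polytopes, so $N$ is tame, a contradiction.

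\emph{Step 5: conclusion.}
By (B), some elevation of $N$ to $M_{n+1}$ is sharp and bad. It has the same root $Z$, so Steps 3 and 4 apply to it. Continuing, we get thin elevations of $N$ at all higher levels. Thus the kernel of $\theta$ on $\pi_1N$ lies in every $\pi_1M_m$, and is trivial. Then $\pi_1N$ is cyclic and $N$ is tame. This is the final contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{segment}]
The classes $\beta+r\theta$, $r\in\Q$, expose finitely many faces of $\B(M)$. For each face, cut $M$ along a norm-minimizing surface dual to a multiple of one such class. The resulting pieces are tame, with a common $m$ and $L$. By Theorem \ref{polytope}, every $[0,m]$--face of $\B(M'')^{\beta+r\theta}$ is spanned by $L$, for every finite cover $M''\to M_m$.

Put $M'=M_m$, list the bases at levels $0,\dots,m$ as $\xi_1,\dots,\xi_k$, and set
$$\beta'=\beta+\epsilon_1\xi_1+\dots+\epsilon_k\xi_k,\qquad 1\gg\epsilon_1\gg\dots\gg\epsilon_k>0,$$
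with rational $\epsilon_i$. For a rational polytope $P$, rational classes $\xi,\xi'$ and small $\epsilon>0$, every face exposed by $\xi+\epsilon\xi'+s\theta$, with $s$ in a given compact interval, has the form $(P^{\xi+r\theta})^{\xi'+r'\theta}$ with $r,r'\in\Q$. One sees this by intersecting the normal fan of $P$ with the $(s,\epsilon)$--plane. By induction, each face $\B(M')^{\beta'+s\theta}$ with $s\in[0,1]$ is a $[0,m]$--face of some $\B(M')^{\beta+r\theta}$. Taking preimages, the same holds in every $M''$. So $\beta'+s\theta$ is elementary.
\end{proof}

\section{Crossing walls}\label{Sec-wall}

In this section, we join the fibrations along a segment of elementary classes by chains. The first lemma says that an elementary class on the boundary of a fibered cone is dual to a surface whose complement is a book of $I$--bundles; compare \cite{AD}. We build the surface with a veering triangulation, capping it off as in \cite{La}.

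\begin{lemma}\label{book}
Let $\alpha$ be a rational elementary class on the boundary of a fibered cone $\mathcal C$ of $M$. Let $\theta\in H^1(M;\Z)$ be such that the line $\alpha+\R\theta$ meets $\mathcal C$. Then a positive multiple of $\alpha$ is dual to an incompressible surface $T$, without spheres or tori, with the following property. The sutured manifold obtained by cutting $M$ along $T$ is the union of a product $Q\times I$ and finitely many taut sutured solid tori, glued along their sutures. Every component of $Q$ has negative Euler characteristic, the sutures are $\pi_1$--injective, and $\theta$ is nonzero on the core of every solid torus.
\end{lemma}

\begin{proof}
Let $\kappa_i$ be the singular orbits of the pseudo-Anosov suspension flow of $\mathcal C$, let $U_i$ be tubes around them, and let $M^\circ$ be the complement of the tubes. The $2$--skeleton of Agol's veering triangulation of $M^\circ$ is a transversely oriented branched surface. Let $\Gamma$ be its directed dual graph. We use the following facts \cite{Ag2,FG,La,LMT}.
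\begin{itemize}
\item[(V1)] Each vertex of $\Gamma$ has two incoming and two outgoing edges, so $\Gamma$ is strongly connected. Nonnegative integral weights on $\Gamma$ that represent a cohomology class of $M^\circ$ define a carried surface. Its Euler characteristic is minus half the total weight.
\item[(V2)] The punctured fibers of classes in $\mathcal C$ are carried, and classes in $\mathcal C$ are positive on all directed cycles of $\Gamma$. The construction commutes with finite covers.
\item[(V3)] The train track on $\partial U_i$ consists of parallel closed curves, the \emph{ladderpoles}, and of \emph{rungs} crossing the annuli between them, the \emph{ladders}. The core of a ladder crosses its rungs positively and gives a directed cycle of $\Gamma$. It is homotopic in $U_i$ to a positive multiple of $\kappa_i$.
\end{itemize}

Let $\Gamma_0$ consist of all vertices of $\Gamma$, and of the edges lying on directed cycles on which $\alpha$ vanishes. Since $\alpha$ is nonnegative on directed cycles, linear programming duality gives nonnegative weights representing $\alpha$ that vanish exactly on $\Gamma_0$. After scaling $\alpha$, we may take them integral.

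\emph{Step 1: every component of $\Gamma_0$ has cyclic image in $\pi_1M$.}
Let $L$ be a set of loops showing that $\alpha$ is elementary. If the claim fails, Lemma \ref{separate} gives a cover $M'$ and a class $\psi$ that vanishes on the elevations of $L$, but not on the preimage $\Gamma_0'$ of $\Gamma_0$. Then $\psi$ is constant on $\B(M')^\alpha$. So both classes $\alpha\pm\epsilon\psi$ expose this face for small $\epsilon$, and they lie in the closure of the fibered cone containing $\mathcal C$. By (V2), $\psi$ vanishes on the directed cycles of $\Gamma'_0$. These span its homology, as its components are strongly connected. This is a contradiction.

By (V2), $\theta$ is nonzero on every directed cycle on which $\alpha$ vanishes. So $\theta$ is injective on each of these cyclic images. Likewise $\theta(\kappa_i)\neq0$ whenever $\alpha(\kappa_i)=0$.

\emph{Step 2: the surface.}
Let $T^\circ$ be the surface defined by the weights. If $\alpha(\kappa_i)>0$, then by (V3) all curves of $T^\circ\cap\partial U_i$ cross the ladders positively. They are coherently oriented meridians, because $\alpha$ vanishes on the meridian. Cap them off with $\alpha(\kappa_i)$ disks. If $\alpha(\kappa_i)=0$, all rungs on $\partial U_i$ have weight zero. The curves are then copies of ladderpoles, with total homology class zero in $\partial U_i$. Join them in pairs by disjoint annuli in $U_i$, respecting orientations. This gives a closed surface $T$ dual to $\alpha$.

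Its Euler characteristic is $\sum_i\alpha(\kappa_i)$ minus half the total weight. By (V1), coboundaries have total weight zero, so this expression is a linear function of the cohomology class. It equals $-x$ on $\mathcal C$ by (V2), and hence $\chi(T)=-x(\alpha)$. Each component of $T$ has positive intersection with some directed cycle, so it is neither a sphere nor a torus. Thus $T$ is norm-minimizing and incompressible.

\emph{Step 3: its complement.}
Let $W$ be $M$ cut along $T$. Take the regions between consecutive sheets of $T^\circ$ along the faces and edges of the triangulation, together with the regions between consecutive meridian disks. They form a product $Q\times I$ running from $R_-$ to $R_+$. Let $N$ be the closure of its complement in $W$.

The part $N\cap M^\circ$ consists of the tetrahedra, glued along the faces and edges of weight zero. By Step 1, its components have cyclic image in $\pi_1M$. The rest of $N$ consists of the solid tori into which $T$ cuts the tubes with $\alpha(\kappa_i)=0$. They meet $N\cap M^\circ$ along unions of ladders, which have nontrivial image. Maximal cyclic subgroups of $\pi_1M$ are malnormal, so gluing along such surfaces keeps the images cyclic. Hence every component of $N$ has cyclic image, on which $\theta$ is injective.

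An inessential curve of $\partial Q$ gives an annulus cutting off a ball $D^2\times I$ from $W$, since $T$ is incompressible and $W$ is irreducible. Assign each outermost such ball to whichever of $Q\times I$ and $N$ surrounds it. Then move the components of $Q\times I$ with annular base into $N$. These operations preserve the stated property of the images. Now every component of $Q$ has negative Euler characteristic, and the annuli $\partial Q\times I$ are incompressible. So the components of $N$ are irreducible and $\pi_1$--injective, with infinite cyclic groups. They are the required solid tori.
\end{proof}

\begin{proposition}\label{chain}
Let $\beta,\theta\in H^1(M;\Q)$. Suppose that $\beta$ is fibered, and that each class $\beta+s\theta$, $s\in[0,1]$, is fibered or elementary. Then all but finitely many of these classes are fibered. The fibrations of any two rational fibered classes among them are joined by a chain in which every Euler class is a vertex $\B(M)^{\beta+s\theta}$ with $s\in[0,1]$.
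\end{proposition}

\begin{proof}
After rescaling the parameter, assume that $\theta$ is integral. Let $\alpha$ be a class in the closure of the fibered part of the segment. We claim that $\alpha$ has a neighborhood in the line in which all other classes are fibered, and any two rational fibered classes are joined by a chain using only their own Euler classes. The proposition then follows from connectedness and compactness of the segment. By Lemma \ref{isotopy} and the uniqueness of fibrations, it suffices to produce maps $f_0,f_1$ to which Lemma \ref{pencil} applies.

Suppose first that $\alpha$ is fibered. Represent it by a nonsingular closed form $\omega$, and represent $\theta$ by $f_1$. For some $\epsilon>0$, every point lies on a loop along which $\omega>3\epsilon|df_1|$. Choose $|\delta|<\epsilon$ with $\alpha+\delta\theta$ rational, and let $df_0$ be an integral multiple of $\omega+\delta\,df_1$. Lemma \ref{pencil} covers a neighborhood of $\alpha$.

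Otherwise $\alpha$ is rational, and Lemma \ref{book} applies. Each solid torus given by that lemma is the mapping torus of
$$\{z\in\mathbb C:|\operatorname{Re}z^n|\le1,\ |\operatorname{Im}z^n|\le1\}$$
under multiplication by an $n$th root of unity, for some $n\ge1$, with $R_\pm=\{\operatorname{Re}z^n=\pm1\}$. Put $f_0=\frac14\operatorname{Re}z^n$ on it. Extend $f_0$ as the height function on $Q\times[-\frac14,\frac14]$ and on a collar $T\times[\frac14,\frac34]$. Then $f_0\colon M\to\R/\Z$ represents a positive multiple of $\alpha$. Its critical set $\Lambda$ consists of the cores with $n\ge2$. Choose $f_1$ representing $\theta$ that equals, on each solid torus, a nonzero multiple of the projection to the circle.

It remains to find the loops. Form a directed graph with a vertex for each component of $T$. Give it an edge for each component $Q_0$ of $Q$, running from the component below $Q_0\times I$ to the component above it, with weight $-\chi(Q_0)>0$. At a component $T_0$, the incoming and outgoing weights both add up to $-\chi(T_0)$. So every edge lies on a directed cycle.

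Every point off $\Lambda$ and off the collars lies on an ascending arc between two collars. The arc is either vertical in $Q\times I$, or lies in a meridian disk and joins two sides adjacent to a common suture. In both cases it follows an edge of the graph. Close it up along a directed cycle, using vertical arcs in $Q\times I$ and ascending arcs of bounded slope in the collars. Points of the collars lie on such loops too. Since $f_1$ is constant on the meridian disks, $|df_1|/df_0$ is uniformly bounded along all these loops. Lemma \ref{pencil} now proves the claim.
\end{proof}

\section{Virtual realization}\label{Sec-proof}

We can now prove Theorem \ref{main}. For a cover $p\colon M'\to M$ of degree $d$ and $e\in\B(M')$, write $\bar e=p_*e/d\in\B(M)$. If the cover is regular, the pullback of $\bar e$ is the average of the deck translates of $e$. If $e\in\B(M')^\xi$ for a class $\xi$ on $M$, then $\bar e\in\B(M)^\xi$.

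We are free to replace $M$ by a finite cover. So assume that $\pi_1M$ is RFRS and that $b_1(M)\ge2$ \cite{Ag1,Ag3}. These properties pass to further covers. Let $F$ be the smallest face of $\B(M)$ containing $w$, where we allow $F=\B(M)$. Then $w$ lies in the relative interior of $F$.

We first arrange that some vertex of $F$ is the Euler class of a fibration. Take a vertex $v$ of $F$, exposed by a rational class $\xi$. In some regular finite cover, $\xi$ lies in the closure of a fibered cone, with Euler class $e$. Then $\bar e=v$, so the pullback of $v$ is the average of the translates of $e$. Since $w$ is a convex combination of points of $F$ with positive weight on $v$, the smallest face containing the pullback of $w$ contains $e$. Replace $M$ by this cover, and denote the fibered vertex of the new face $F$ by $v_0$. If $F=\{v_0\}$, we are done.

Otherwise, choose an integral class $\beta$ exposing $v_0$. For each other vertex $v$ of $F$, choose an integral class $\beta_v$ exposing $v$ and linearly independent of $\beta$. We require that every class of each segment $[\beta,\beta_v]$ expose a face of $F$. If $F\ne\B(M)$, this holds when all these classes are chosen close enough to a ray exposing $F$. Let $\F_0$ be the fibration of class $\beta$.

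Fix $v$, and apply Proposition \ref{segment} with $\theta=\beta_v-\beta$. Take $\beta'$ close enough to $\beta$ that the following hold in the cover $M'$.
\begin{itemize}
\item The classes $\beta$ and $\beta'$ lie in the same fibered cone.
\item Every vertex exposed by a class of $[\beta',\beta'+\theta]$ lies in a face exposed by a class of $[\beta,\beta_v]$.
\item The face exposed by $\beta'+\theta$ lies in the face exposed by $\beta_v$.
\end{itemize}
This is possible because the normal cones of the vertices are closed and finite in number. Apply Proposition \ref{chain} to $[\beta,\beta']$, and then to $[\beta',\beta'+\theta]$, stopping at a rational fibered class near $\beta'+\theta$. We get a chain on $M'$ that starts at the pullback of $\F_0$. Each of its Euler classes $e$ satisfies $\bar e\in F$, and the last satisfies $\bar e=v$.

Lift these chains, for all $v$, to a common regular finite cover $p\colon\hat M\to M$, and add all their deck translates. Every resulting chain starts at the pullback of $\F_0$. The average of the Euler classes of all their terms is $p^*u$ for some rational point $u\in F$. For each vertex $v$ of $F$, the class $p^*v$ is an average of some of these Euler classes.

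Since $w$ lies in the relative interior of $F$, we can write
$$w=\epsilon u+(1-\epsilon)w'$$
with $\epsilon>0$ rational and $w'$ a rational convex combination of the vertices of $F$. Hence $p^*w$ is a convex combination of the Euler classes of all the terms of our chains, with every coefficient positive and rational. By Proposition \ref{average}, the pullback of $w$ to a further finite cover is the real Euler class of a smooth taut foliation. Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{integral}]
We argue as Xie does for graph manifolds \cite{Xie}. By Theorem \ref{main}, in some finite cover $M'$ the pullback of the given class differs from the Euler class of a taut foliation by a torsion class. That torsion class is the Bockstein of an element of $H^1(M';\Q/\Z)$, so it vanishes in a further finite cover. Pull the foliation back to that cover. For the last assertion, start with the zero class.
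\end{proof}

\end{document}
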